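# Severi degrees beyond the Göttsche threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kleiman and Shende proved that Göttsche's universal polynomial gives the degree of the Severi variety of a rational surface when three loci, chiefly the locus of nonreduced curves, have large codimension. We remove the hypothesis on nonreduced curves. The degree is then Göttsche's polynomial plus universal correction terms, indexed by the decompositions $L=\beta_1+2\beta_2+3\beta_3+\cdots$. On the plane, and on del Pezzo surfaces of degree at least 2, the formula holds with no threshold. We deduce that the Kleiman–Shende bound on the nonreduced locus is always sharp, and that the Göttsche threshold of the plane is exactly $\lceil\delta/2\rceil+1$ for every $\delta\ge3$.

## 1. Introduction

Let $S$ be a smooth projective rational complex surface with canonical class $K$, and let $L$ be a line bundle. Let $|L|^\delta\subset|L|$ be the locus of reduced curves of cogenus $\delta$. The empty set has dimension $-1$.

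### Known results

Göttsche [G] conjectured that $\deg|L|^\delta$ is a universal polynomial $G_\delta(S,L)$ in $L^2,LK,K^2,c_2(S)$ when $L$ is sufficiently ample. Proofs were given by Liu [L], Tzeng [T], and Kool, Shende and Thomas [KST]. The last proof needs only that $L$ is $\delta$-very ample. The best general result I know for rational surfaces is the following.

**Theorem (Kleiman–Shende [KS, Thm. 1]).** *Let $V\subset|L|$ be a closed set containing every $D$ such that*

1. *$D$ is nonreduced, or*
2. *$D$ has a component $\Gamma$ with $-K\Gamma\le0$, or*
3. *$D$ has a nonimmersed component $\Gamma$ with $-K\Gamma=1$.*

*If $\operatorname{codim}V>\delta$, then $|L|^\delta$ has pure codimension $\delta$ and $\deg|L|^\delta=G_\delta(S,L)$.*

For plane curves of degree $d$, this says that the Severi degree $N^{d,\delta}$ equals the node polynomial $G_\delta(d)$ when $\delta\le2d-2$. The *Göttsche threshold* is the least $d^*$ such that $N^{d,\delta}=G_\delta(d)$ for all $d\ge d^*$. Block [B] showed by computer that it equals $\lceil\delta/2\rceil+1$ for $3\le\delta\le14$. Determining just when the polynomial gives the Severi degree is the second problem in Kleiman's list [K].

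### New results

Put $v(\beta)=\beta(\beta-K)/2$. A *decomposition* $\beta\vdash L$ is a sequence $(\beta_1,\beta_2,\dots)$ of effective classes, zero allowed, with $\sum k\beta_k=L$. There are finitely many. The *trivial* one is $(L,0,\dots)$. Define

$$c(\beta)=\prod_k k^{3v(\beta_k)}\Big(\frac{2^{k-1}}{k!^2}\Big)^{-K\beta_k}\ \prod_{k<l}\Big(\frac{l+k}{l-k}\Big)^{2\beta_k\beta_l}.$$

We construct universal series $F_0,F_1,F_2,F_3\in\mathbb Q[[h_1,h_2,\dots]]$, of orders at least $3,2,1,1$. With $\partial_k=\partial/\partial h_k$, set

$$\Psi_\beta=\tfrac12\sum_{k,l}(\beta_k\beta_l)\,\partial_k\partial_lF_0-\sum_k(K\beta_k)\,\partial_kF_1+K^2F_2+c_2(S)F_3,$$

$$R(\beta;n)=c(\beta)\,\Big[\prod_kh_k^{v(\beta_k)}\Big]\ \Big(\sum_kkh_k\Big)^n\exp\Psi_\beta .$$

The brackets extract a coefficient, which is zero if some $v(\beta_k)<0$.

Let $N(L;n)$ be the Gromov–Witten invariant of $S$ in class $L$ with $n$ point insertions and genus $g=n+KL+1$. Domains may be disconnected, but no connected component is contracted. We set $N(0;n)=1$ for $n=0$, and $N(0;n)=0$ otherwise.

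**Theorem A.** *For every rational surface $S$, every $L$, and every $n\ge0$,*

$$N(L;n)=\sum_{\beta\vdash L}R(\beta;n).\tag{1}$$

*If $L$ is effective and $\delta=v(L)-n\ge0$, the trivial decomposition contributes $G_\delta(S,L)$.*

Call an integral curve $\Gamma$ *rigid* if it is rational and $-K\Gamma=1$.

**Theorem B.** *Suppose $|L|$ contains a reduced curve. Let $V\subset|L|$ be a closed set containing every $D$ that satisfies condition 2 or 3 above. Suppose $\operatorname{codim}V>\delta$, and put $n=\dim|L|-\delta$. Then $|L|^\delta$ has pure codimension $\delta$, and*

$$\deg|L|^\delta=\sum_m\ \prod_\Gamma\frac{(-1)^{m_\Gamma}(1-m_\Gamma)}{m_\Gamma!}\sum_{\beta\,\vdash\,L-\sum m_\Gamma\Gamma}R(\beta;n).\tag{2}$$

*Here $m$ runs over the finitely supported functions from rigid curves to $\mathbb Z_{\ge0}$. Only finitely many terms are nonzero.*

On a del Pezzo surface of degree at least 2, the Hodge index theorem shows that every integral curve with $-K\Gamma=1$ is a $(-1)$-curve. So one may take $V=\emptyset$, and (2) holds for all $\delta\le\dim|L|$. On $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$, only $m=0$ occurs.

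**Theorem C.** *In the setting of Theorem B, let $|L|_{\rm nr}$ be the locus of nonreduced curves.*

- *If $\operatorname{codim}|L|_{\rm nr}>\delta$, then (2) reduces to the Kleiman–Shende formula $\deg|L|^\delta=G_\delta(S,L)$.*
- *If $\operatorname{codim}|L|_{\rm nr}=\delta$, then $\deg|L|^\delta>G_\delta(S,L)$.*

**Theorem D.** *Let $d\ge2$, $a=d-2$ and $\nu=\binom d2$. Then*

$$N^{d,2d-1}-G_{2d-1}(d)=16\cdot9^{a}\,\nu(\nu+1),$$

$$N^{d,2d}-G_{2d}(d)=8\cdot9^{a-1}\,\nu\,(27a^4-37a^3-551a^2-751a-540).$$

*Neither difference vanishes. Hence the Göttsche threshold is exactly $\lceil\delta/2\rceil+1$ for every $\delta\ge3$.*

*Moreover, for each $j\ge0$ there is a polynomial $P_j$ such that $N^{d,2d-1+j}-G_{2d-1+j}(d)=9^dP_j(d)$ for all $d\ge\max(5,j+2)$.*

The series $F_i$ are defined from an explicit sum over partitions. I do not obtain closed forms for them.

### Method and credit

We use stable pairs on the total space of $K$. Kool and Thomas [KT] showed that the pairs lying scheme-theoretically in $S$ produce $G_\delta$. The other $\mathbb C^*$-fixed pairs form nested Hilbert schemes of the kind studied in [GSY, GT], and they produce our corrections.

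The main difficulty is that the Gromov–Witten/pairs correspondence controls only the sum of all contributions at $q=1$, while we need each one separately. We separate them in §5 by blowing up. The local series of §3 is of Nekrasov type, and the blow-up factors are modelled on [NY].

## 2. Stable pairs and a pole bound

Let $S_\ell$ be the total space of $\mathcal O_{\mathbb P^1}(\ell)$, with zero section $\Sigma$. Call a smooth toric surface *admissible* if it is projective, or is obtained from some $S_\ell$ with $\ell<0$ by repeatedly blowing up fixed points. In §§2–5, $S$ is admissible and $L\neq0$ is a compact curve class.

Let $\pi:X\to S$ be the total space of $K$. It carries the action of the torus of $S$, with equivariant parameters $\varepsilon_1,\varepsilon_2$. It also carries the $\mathbb C^*$ scaling the fibres, whose parameter we set to $1$. For a fixed point $p_0\in S$, define the equivariant stable pairs series

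$$P(L;n)=\sum_\chi(-q)^\chi\int_{[P_\chi(X,L)]^{\rm vir}}\tau_0(\pi^*[p_0])^n .$$

We use the equivariant Gromov–Witten/pairs correspondence for quasi-projective toric threefolds with primary insertions ([MOOP, MPT]; see [PP, Thms. 1, 2]). It says that $P(L;n)$ is a rational function of $q,\varepsilon_1,\varepsilon_2$, and that at $q=e^{iu}$ it equals the disconnected Gromov–Witten series of $X$. Localizing that series with respect to the fibre $\mathbb C^*$ gives

$$P(L;n)\big|_{q=e^{iu}}=\sum_gu^{2g-2}\int_{[\overline M'_{g,n}(S,L)]^{\rm vir}}c\big(-R\Gamma(f^*K)\big)\prod_{i=1}^n\mathrm{ev}_i^*[p_0].\tag{3}$$

Let $\mathfrak o\subset\mathbb Q((q))$ be the local ring of rational functions regular at $q=1$. Put

$$\eta=-(1-q)^2/q=(2\sin(u/2))^2 .$$

**Lemma 1.** *The series $\eta^{-n-KL}P(L;n)|_{\varepsilon_1=0,\ \varepsilon_2=\eta x}$ lies in $\mathfrak o[[x]]$. Its value at $x=0$, $q=1$ is $N(L;n)$.*

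*Proof.* In both theories the fixed loci of the fibre $\mathbb C^*$ are proper. So the coefficients of both the $q$-expansion and the $u$-expansion are regular at $\varepsilon=0$.

We first check that both expansions commute with expansion in $\varepsilon$. Let $A\supset\mathbb Q$ be a discrete valuation ring. Suppose the expansions of $f\in\operatorname{Frac}(A)(q)$ at $q=0$ and $q=1$ have coefficients in $A$. Write $f=q^a(1-q)^bP_1/P_2$, with $P_1,P_2$ coprime, $P_2\in A[q]$ primitive, and $P_2(0)P_2(1)\ne0$. Then $P_1\in A[q]$.

Bézout's identity gives a nonzero $c\in A$ with $c/P_2\in A[[q]]$. Take $c$ of minimal valuation. Reducing $P_2\cdot(c/P_2)=c$ modulo the maximal ideal shows that $c$ is a unit, and hence so is $P_2(0)$. Likewise $P_2(1)$ is a unit.

Apply this to $\mathbb Q(\varepsilon_2)[\varepsilon_1]_{(\varepsilon_1)}$, and then to $\mathbb Q[\varepsilon_2]_{(\varepsilon_2)}$. We get $P|_{\varepsilon_1=0}=\sum_{s\ge0}f_s(q)\varepsilon_2^s$, where each $f_s$ is rational and its two expansions can be computed termwise.

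The virtual dimension in (3) is $g-1-KL+n$. So $f_s$ involves only the Chern class of index $s+g-1-KL-n$, and this index must be nonnegative. Thus $f_s=O(u^{2(n+KL-s)})$. For $s=0$, the coefficient of $u^{2(n+KL)}$ is $N(L;n)$. ∎

## 3. Localization

### A local series

A bar denotes the dual of a character, and $\mathsf e(\sum n_ie^{x_i})=\prod x_i^{n_i}$ is the Euler class. Put

$$t_i=e^{-\varepsilon_i},\qquad\Delta=(1-t_1)(1-t_2),\qquad w=e^\mu .$$

The monomial ideal in $\mathbb C[x_1,x_2]$ of a partition $\lambda$ has class $I_\lambda=1-\Delta\sum_{(a,b)\in\lambda}t_1^at_2^b$. The character

$$\mathsf N_{\lambda\lambda'}=(1-\bar I_\lambda I_{\lambda'})/\Delta=\chi(\mathcal O,\mathcal O)-\chi(I_\lambda,I_{\lambda'})$$

is an honest representation of dimension $|\lambda|+|\lambda'|$. For $\lambda=\lambda'$ it is the tangent space to the Hilbert scheme [CO, NY].

Fix $r$. For a tuple of partitions $\lambda=(\lambda^0,\dots,\lambda^{r-1})$, put

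$$J_i=e^{h_{i+1}+\dots+h_r}I_{\lambda^i},\qquad W=\sum_{i<r}w^iJ_i,\qquad U=w^r+(1-w)W,$$

with $\lambda^r=\emptyset$ and $J_r=1$. Define

$$T_\lambda=\frac{1-U\bar U}{\Delta(1-w^{-1})}=\frac{(w-1)W\bar W+w^{1-r}W-w^r\bar W}{\Delta}.\tag{4}$$

Then $T_\lambda-T_\emptyset$ has rank $0$ and is an integer combination of twists of the $\mathsf N_{\lambda^i\lambda^j}$. Its $w^0$-part is

$$\sum_{i<r}\big(\mathsf N_{\lambda^i\lambda^i}-e^{h_{i+1}}\mathsf N_{\lambda^{i+1}\lambda^i}\big).\tag{5}$$

Set

$$Z=\sum_\lambda(-q)^{|\lambda|}\,\mathsf e(T_\emptyset-T_\lambda).$$

**Lemma 2.** *Suppose each $h_k$ lies in $\mathbb Z_{\ge0}\varepsilon_1+\mathbb Z_{\ge0}\varepsilon_2$, so that each $J_i$ is the class of a monomial fractional ideal. Then the $\lambda$-term of $Z$ vanishes unless $J_0\supset J_1\supset\dots\supset J_r=\mathcal O$.*

*Proof.* We have $\operatorname{Ext}^2(J_{i+1},J_i)=0$ on $\mathbb C^2$. So the trivial character occurs in $e^{h_{i+1}}\mathsf N_{\lambda^{i+1}\lambda^i}$ with multiplicity

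$$1-\dim\operatorname{Hom}(J_{i+1},J_i)^{\rm fix}+\dim\operatorname{Ext}^1(J_{i+1},J_i)^{\rm fix}.$$

This is positive if $J_{i+1}\not\subset J_i$. No denominator vanishes. ∎

In particular, setting $h_r=0$ gives the series for $r-1$, and $Z|_{h=0}=1$. So we may suppress $r$.

**Lemma 3.** *For $\mu=1-\varepsilon_1-\varepsilon_2$, the series $\Phi=\varepsilon_1\varepsilon_2\log Z$ is a power series in $q$, $h$, $c_1=\varepsilon_1+\varepsilon_2$ and $c_2=\varepsilon_1\varepsilon_2$.*

*Proof.* Keep $\mu$ independent, and let $\phi(h,\mu;\varepsilon_1,\varepsilon_2)$ be a $q$-coefficient of $\log Z$. It is homogeneous of degree $0$ and symmetric in $\varepsilon_1,\varepsilon_2$. Its denominator is a product of linear forms that either involve $\mu$ or involve only $\varepsilon$. The first kind become units after the substitution, so we need only control the second kind.

Consider a toric surface $S$ with equivariant line bundles, whose weights shift $h_k$ and $\mu$ at each fixed point. By localization, the product of the series $Z$ over the fixed points is a generating series of equivariant integrals over $\prod_iS^{[n_i]}$. Indeed, the terms $\mathsf N_{\lambda^i\lambda^i}$ of (5) are the tangent spaces. Every other term is the restriction of a class $\chi(M)-R\mathrm{Hom}(\mathcal I_i,\mathcal I_j\otimes M)$, twisted by a nonzero weight in $(h,\mu)$. Its Euler class is therefore defined in completed equivariant cohomology over $\mathbb Q(h,\mu)$.

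First take $S=\mathbb C^2$. Its Hilbert scheme is proper over the affine space $\operatorname{Sym}^n\mathbb C\times\operatorname{Sym}^n\mathbb C$, whose weights are multiples of $\varepsilon_1$ or $\varepsilon_2$. So the poles of the second kind lie on $\varepsilon_1\varepsilon_2=0$.

Next take $S=S_\ell$, for any $\ell$. The torus scaling the fibres of $S_\ell$ has compact fixed loci on the Hilbert schemes. Hence, for all $b\in\mathbb Z^r$ and $b'\in\mathbb Z$,

$$\phi(h,\mu;\varepsilon_1,\varepsilon_2)+\phi(h+b\varepsilon_1,\ \mu+b'\varepsilon_1;\ -\varepsilon_1,\ \varepsilon_2-\ell\varepsilon_1)$$

has no pole along $\varepsilon_1=0$.

Suppose the leading polar term of $\phi$ is $\psi\,\varepsilon_1^{-s}$ with $s\ge2$. Subtracting the case $b=b'=\ell=0$ gives $(b\cdot\partial_h+b'\partial_\mu-\ell\partial_{\varepsilon_2})\psi=0$. So $\psi$ is constant. But $\psi$ is homogeneous of degree $s>0$, so $\psi=0$, a contradiction. By symmetry the pole along $\varepsilon_2=0$ is also at most simple. ∎

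### The global formula

Let $D=(D_1,D_2,\dots)$ be a sequence of compact torus-invariant effective divisors, almost all zero. Linearize $\mathcal O(D_k)$ so that its canonical section is invariant, and write $D_k$ also for its equivariant first Chern class.

**Proposition 4.** *There are universal elements $A_k,B_k,A_{kl}\in\mathbb Q((q))^\times$ and a universal series $\mathcal F\in\mathbb Q[[q]][[h,c_1,c_2]]$ such that*

$$P(L;n)=\sum_{D:\ \sum k[D_k]=L}\Big(\sum_kkD_k|_{p_0}\Big)^nC(D),$$

*where*

$$C(D)=\Lambda(D)\ \prod_k\mathsf e\big(\chi(\mathcal O_S)-\chi(\mathcal O_S(D_k))\big)\ \exp\int_S\mathcal F(D,c_1(S),c_2(S)),$$

$$\Lambda(D)=\prod_kA_k^{v(D_k)}B_k^{-KD_k}\prod_{k<l}A_{kl}^{D_kD_l}.$$

*The series $\mathcal F$ vanishes at $h=0$. It has only terms of degree at least $3$, where $\deg h_k=\deg c_1=1$ and $\deg c_2=2$.*

*Proof.* On a local toric surface, the torus-fixed stable pairs are isolated reduced points [PT1, Thm. 1 and §§2–3]. Each contributes $\mathsf e(-T^{\rm vir})$, where $T^{\rm vir}=\chi(\mathcal O,\mathcal O)-\chi(I^\bullet,I^\bullet)$.

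*Fixed points.* Decompose a fixed pair $\mathcal O_X\to\mathcal G$ under the fibre $\mathbb C^*$, so that $\pi_*\mathcal G=\bigoplus_{i\ge0}\mathcal G_i\otimes K^{-i}$. The pair amounts to stable pairs $\mathcal O_S\to\mathcal G_i$ together with maps of pairs $\mathcal G_i\to\mathcal G_{i+1}$.

Let $C_i$ be the support of $\mathcal G_i$. Then $\mathcal Ext^1(\mathcal G_i,\mathcal O_S)=J_i/\mathcal O_S$, where $\mathcal O_S\subset J_i\subset\mathcal O_S(C_i)$ and the second inclusion has finite colength. This sets up a bijection between stable pairs on $S$ and such $J_i$ [PT2, App. B]. Since $\mathcal Ext^1(-,\mathcal O_S)$ is a duality on pure one-dimensional sheaves, a map of pairs exists exactly when $J_{i+1}\subset J_i$, and it is then unique.

So the fixed pairs are the chains of invariant fractional ideals $J_0\supset\dots\supset J_r=\mathcal O_S$ with compact $C_i$. Put $D_k=C_{k-1}-C_k$. The chain is determined by $D$ and by a tuple of partitions $\lambda_p$ at each fixed point $p$. The curve class is $\sum kD_k$, and each insertion restricts to $\sum kD_k|_{p_0}$. Riemann–Roch gives $\chi(\mathcal G)=\chi_0+\sum_p|\lambda_p|$, where

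$$\chi_0=-\sum_kk\,v(D_k)-\sum_k\binom{k+1}2KD_k-\sum_{k<l}k\,D_kD_l.\tag{6}$$

At $p$, let $\varepsilon_1,\varepsilon_2$ be the tangent weights, and put $h_k=D_k|_p$ and $\mu=1-\varepsilon_1-\varepsilon_2$. The class of $I^\bullet$ at $p$ is $1-(1-w^{-1})\sum_iw^{-i}(1-\bar J_i)=\bar U$. Hence $T^{\rm vir}=\sum_pT_{\lambda_p}$. By Lemma 2 we may sum over all tuples $\lambda_p$, nested or not. So, apart from the insertions, $D$ contributes

$$(-q)^{\chi_0}\ \mathsf e\Big(-\sum_pT_\emptyset|_p\Big)\ \exp\int_S\Phi(D,c_1,c_2).\tag{7}$$

*The middle factor.* We have $\sum_pT_\emptyset|_p=\chi(S,\Delta T_\emptyset)$, where $e^{h_k}$ stands for $\mathcal O(D_k)$ and $w$ stands for $K$ with fibre weight $1$. The Laurent polynomial $\Delta T_\emptyset$ vanishes at $h=0$. It is therefore an integer combination of terms $w^j(M-1)$, with $M$ a monomial in the $\mathcal O(D_k)^{\pm1}$. Its $w^0$-part is $\sum_k(\mathcal O(D_k)-1)$, which gives the Euler classes in $C(D)$.

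For $j\ne0$, put $Q=\chi(K^j\otimes(M-1))$. The Euler class of the corresponding term is

$$j^{\operatorname{rk}Q}\exp\sum_{a\ge1}(-1)^{a-1}(a-1)!\,j^{-a}\operatorname{ch}_aQ,\qquad\operatorname{ch}Q=\int_Se^{-jc_1}(\operatorname{ch}M-1)\operatorname{td}S.$$

The rank of $Q$ is a universal integer combination of the numbers $v(D_k)$, $KD_k$ and $D_kD_l$ with $k<l$. The exponent is the integral of a universal series with terms of degree at least 3.

In (7), the linear part of $\Phi$ integrates to zero because the $D_k$ are compact. Collect $(-q)^{\chi_0}$, the powers of the integers $j$, and the contribution of the quadratic part of $\Phi$ into $\Lambda$. Collect the rest into $\mathcal F$. ∎

## 4. The constants

**Proposition 5.** *The elements $A_k/\eta$, $\eta^kB_k$ and $A_{kl}$ are units of $\mathfrak o$. Their values at $q=1$ are, respectively,*

$$k^3,\qquad\frac{2^{k-1}}{k!^2},\qquad\Big(\frac{l+k}{l-k}\Big)^2 .$$

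*Proof.* **Step 1: reduction to $\Phi$.** Write the quadratic part of $\Phi$ as $\frac12\sum a_{kl}h_kh_l+c_1\sum b_kh_k$. For $\lambda=\emptyset$,

$$U=1+\sum_k(1-w^k)h_k+\tfrac12\sum_{k,l}(1-w^{\min(k,l)})h_kh_l+\cdots.$$

So the part of $\Delta T_\emptyset$ that is quadratic in $h$ is $\frac12\sum_k Y_kh_k^2+\sum_{k<l}(Y_l-Y_{l-k})h_kh_l$, where

$$Y_k=\frac{2-w^k-w^{-k}}{1-w^{-1}}=\sum_{j=0}^{k-1}w^{-j}-\sum_{j=1}^kw^j .$$

This quadratic part determines how the ranks above depend on $v(D_k)$ and $D_kD_l$. At $\mu=1$ we have $\mathsf e(1-Y_k)=(-1)^{k-1}k$. Together with (6), this gives

$$A_k=-kq^{-k}e^{a_{kk}},\qquad A_{kl}=\frac l{l-k}\,q^{-k}e^{a_{kl}}\quad(k<l).\tag{8}$$

**Step 2: an explicit specialization.** Let $I=\{k\}$ or $I=\{k,l\}$ with $k<l$. Set $h_j=\varepsilon_2$ for $j\in I$ and $h_j=0$ otherwise. Then set $\varepsilon_1=-\varepsilon_2=\varepsilon$, $\mu=1$ and $z=e^{-\varepsilon}$. Call the resulting series $Z_I$. No denominator vanishes, because the tangent weights become $\pm\varepsilon$ times hook lengths. By Lemma 3,

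$$\log Z_I=\varepsilon^{-1}\sum_{j\in I}f_j(q)-\tfrac12\sum_{i,j\in I}a_{ij}+O(\varepsilon),\tag{9}$$

where $\sum f_jh_j$ is the linear part of $\Phi$.

By Lemma 2, in a nonzero term $\lambda^i$ has at most $s_i=\#\{j\in I:j>i\}$ rows. Put $\mathcal P_i=\{\lambda^i_a+s_i-a:1\le a\le s_i\}$ and $X_i=\sum_{p\in\mathcal P_i}z^p$. Then $J_i=1+(z-1)X_i$, and

$$e^{h_{i+1}}\mathsf N_{\lambda^{i+1}\lambda^i}=\frac{(s_i-s_{i+1})z-zX_i+\bar X_{i+1}}{1-z}-X_i\bar X_{i+1}.$$

The constant term of this character is $s_{i+1}-|\mathcal P_i\cap\mathcal P_{i+1}|$. So the nonzero terms are those with $\mathcal P_{i+1}\subset\mathcal P_i$ for all $i$. They are indexed by distinct integers $p_j\ge0$ for $j\in I$, through $\mathcal P_i=\{p_j:j>i\}$. For these terms,

$$U=1+(z-1)\sum_{j\in I}(1-w^j)z^{p_j},\qquad|\lambda|=\sum_{j\in I}jp_j-\text{const}.$$

By (4), up to a term independent of the $p_j$, we have $T_\lambda=(\Omega+\bar\Omega)/(1-w^{-1})$, where

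$$\Omega=\sum_{j\in I}(1-w^j)(z+\dots+z^{p_j})-(1-w^k)(1-w^{-l})z^{p_k-p_l}.$$

The last term is omitted if $I=\{k\}$.

Write $\Omega=(1-w^{-1})H$. The expression for $T_\lambda$ becomes $H-w\bar H$, whose Euler class is $(-1)^{\operatorname{rk}H}\mathsf e(\Omega)$. Since $\operatorname{rk}H=-\sum jp_j$, this sign cancels the sign in $(-q)^{|\lambda|}$. Hence $Z_I$ is the sum of the terms

$$\prod_{j\in I}\Big(q^{jp_j}\prod_{a=1}^{p_j}\frac{a-j/\varepsilon}{a}\Big)\cdot\rho\big(-\varepsilon(p_k-p_l)\big),\qquad\rho(y)=\frac{y(y+k-l)}{(y+k)(y-l)},\tag{10}$$

divided by the term corresponding to $\lambda=\emptyset$. Again $\rho$ is omitted if $I=\{k\}$.

For $I=\{k\}$, the binomial theorem gives $Z_{\{k\}}=(1-q^k)^{k/\varepsilon-1}$. By (9), $e^{a_{kk}}=(1-q^k)^2$. So $A_k=k(2\sin(ku/2))^2$, which proves the first claim.

For $I=\{k,l\}$ we may allow $p_k=p_l$, since $\rho(0)=0$. Treat $Q_k=q^k$ and $Q_l=q^l$ as independent variables. Multiplying each term by $-\varepsilon p_j$ amounts to applying $-\varepsilon Q_j\partial_{Q_j}$. Conjugated by $(1-Q_j)^{j/\varepsilon-1}$, this operator becomes

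$$-\varepsilon Q_j\partial_{Q_j}+(j-\varepsilon)\frac{Q_j}{1-Q_j}.$$

At $\varepsilon=0$ it is multiplication by $y_j=jq^j/(1-q^j)$. Since $\rho$ is a power series, the sum of the terms (10) equals $Z_{\{k\}}Z_{\{l\}}\,\big(\rho(y_k-y_l)+O(\varepsilon)\big)$.

The term for $\lambda=\emptyset$ has $(p_k,p_l)=(1,0)$ and equals $q^k\big((l-k)/l+O(\varepsilon)\big)$. By (8) and (9),

$$A_{kl}=1/\rho(y_k-y_l).$$

As $q\to1$ we have $y_k-y_l\to(l-k)/2$. This proves the third claim.

**Step 3: the $B_k$.** Take $S=S_{-1}$, $L=d\Sigma$ and $n=0$. For $D_k=d_k\Sigma$, the Euler class in $C(D)$ is a homogeneous polynomial of degree $\sum\binom{d_k}2$. So at $\varepsilon=0$,

$$P(d\Sigma;0)=\sum_I\ \prod_{k\in I}B_k\prod_{k<l\in I}A_{kl}^{-1},$$

where $I$ runs over the sets of positive integers with sum $d$.

The only stable map in class $d\Sigma$ with $g-1=-d$ consists of $d$ disjoint copies of $\Sigma$. It is unobstructed, so $N(d\Sigma;0)=1/d!$. By Lemma 1 and induction on $d$, each $\eta^dB_d$ lies in $\mathfrak o$. Their values $\gamma_d$ at $q=1$ are determined recursively by

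$$\sum_I\ \prod_{k\in I}\gamma_k\prod_{k<l\in I}\Big(\frac{l-k}{l+k}\Big)^2=\frac1{d!}.$$

Schur's identity for strict partitions [S] states that

$$\sum_I2^{d-|I|}\Big(\frac{d!}{\prod_{k\in I}k!}\prod_{k<l\in I}\frac{l-k}{l+k}\Big)^2=d!.$$

So $\gamma_k=2^{k-1}/k!^2$. ∎

Consequently, if $D$ has classes $\beta\vdash L$, then

$$\eta^{-KL-\sum v(\beta_k)}\Lambda(D)\ \text{ is a unit of }\mathfrak o,\text{ with value }c(\beta)\text{ at }q=1.\tag{11}$$

## 5. Regularity of the universal series

Write the degree-$s$ part of $\mathcal F$ as $\mathcal F^s=\sum_{i,j}\varphi^s_{ij}(h)c_1^ic_2^j$. The polynomial $\varphi^s_{ij}$ is homogeneous of degree $s-i-2j$.

**Proposition 6.** *For $j=0,1$, the coefficients of $\eta^{s-2}\varphi^s_{ij}$ lie in $\mathfrak o$.*

We need a form of Prony's method.

**Lemma 7.** *Let $z_1,\dots,z_t\in\mathbb Q((q))((x))$ have leading coefficients in $\mathfrak o^\times$. Let $\theta_1,\dots,\theta_t\in\mathbb Q((q))[[x]]$ have constant terms in $\mathfrak o$, with distinct values at $q=1$. If $\sum_iz_i\theta_i^b\in\mathfrak o((x))$ for all $b\ge0$, then every $z_i$ lies in $\mathfrak o((x))$.*

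*Proof.* The $t\times t$ Hankel determinant of these sums is $\prod z_i\prod_{i<j}(\theta_i-\theta_j)^2$. It lies in $\mathfrak o((x))$ and its leading coefficient is a unit, so it is a unit. By Cramer's rule, $\prod(y-\theta_i)$ has coefficients in $\mathfrak o((x))$, hence in $\mathfrak o[[x]]$. Hensel's lemma gives $\theta_i\in\mathfrak o[[x]]$. Now invert the Vandermonde matrix. ∎

*Proof of Proposition 6.* **Step 1: one blow-up.** Blow up a fixed point $p$ with tangent weights $\varepsilon_1,\varepsilon_2$, and let $E$ be the exceptional curve. Put $h_k=D_k|_p$, and let $\tilde D_k$ be the pullback of $D_k$ plus $m_kE$. Proposition 4 gives $C(\tilde D)=C(D)\,\Theta_m(h;\varepsilon_1,\varepsilon_2)$, where

$$\Theta_m=\prod_kA_k^{-m_k(m_k-1)/2}B_k^{m_k}\prod_{k<l}A_{kl}^{-m_km_l}\cdot\prod_ke_{m_k}(h_k)\cdot\exp\Xi_m .$$

For an integer $m$, the polynomial $e_m$ has degree $m(m-1)/2$ and is given by

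$$e_m(h)=\prod_{\substack{a,b\ge0\\a+b<-m}}(h-a\varepsilon_1-b\varepsilon_2)\quad(m\le0),\qquad e_m(h)=\prod_{\substack{a,b\ge1\\a+b\le m}}(h+a\varepsilon_1+b\varepsilon_2)\quad(m>0).$$

These are the Euler classes of $\mathcal O/\mathfrak m_p^{-m}$ and of the first direct image of $\mathcal O(mE)$, twisted by $e^h$. Writing $\mathcal F$ as a function of the tangent weights,

$$\Xi_m=\frac{\mathcal F(h+m\varepsilon_1;\varepsilon_1,\varepsilon_2-\varepsilon_1)}{\varepsilon_1(\varepsilon_2-\varepsilon_1)}+\frac{\mathcal F(h+m\varepsilon_2;\varepsilon_1-\varepsilon_2,\varepsilon_2)}{(\varepsilon_1-\varepsilon_2)\varepsilon_2}-\frac{\mathcal F(h;\varepsilon_1,\varepsilon_2)}{\varepsilon_1\varepsilon_2}.$$

The poles cancel, so $\Xi_m$ is a power series in $h,\varepsilon$ without constant term.

If $D_k$ is effective and $\tilde D_k$ is not, then $e_{m_k}(h_k)=0$. So we may sum over all finitely supported integer vectors $m$, without imposing effectivity.

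**Step 2: many blow-ups.** Fix $\ell<0$ and $d\ge1$. On $S_\ell$, the sequences $D$ of total class $d\Sigma$ are $D_k=d_k\Sigma$, where $\mathbf d=(d_k)$ satisfies $d_k\ge0$ and $\sum kd_k=d$. At one fixed point, let $\varepsilon_1$ be the weight along $\Sigma$ and $\varepsilon_2$ the normal weight. Then $h_k=d_k\varepsilon_2$ there. For $j\ge1$, define

$$z_{\mathbf d}=\eta^{-dK\Sigma}\,C(D)\big|_{\varepsilon_1=0,\ \varepsilon_2=\eta x},\qquad\theta_j(\mathbf d)=\frac{\eta^{-j}}x\sum_{\sum km_k=-j}\Theta_m(\eta x\,\mathbf d;\,0,\eta x).$$

The last sum is finite, because its nonzero terms have $m_k\ge-d_k$ for all $k$.

The Euler class in $C(D)$ is that of $\bigoplus_k\bigoplus_{i=1}^{d_k}H^1(\mathcal O_\Sigma(i\Sigma))$. At $\varepsilon_1=0$ it is a positive integer times $\varepsilon_2^{-\sum v(D_k)}$. By (11), the leading coefficient of $z_{\mathbf d}$ is a unit of $\mathfrak o$.

Now blow up $b$ times: first at the chosen fixed point, and then each time where the proper transform of $\Sigma$ meets the last exceptional curve. Each step changes the local data at the centre by

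$$(h;\varepsilon_1,\varepsilon_2)\mapsto(h+m\varepsilon_1;\ \varepsilon_1,\ \varepsilon_2-\varepsilon_1).$$

At $\varepsilon_1=0$ this is no change, so the sums over the successive vectors $m$ factor.

Apply Lemma 1 with $n=0$ to the class $d\Sigma-\sum j_iE_i$, where all classes are total transforms. We obtain

$$\sum_{\mathbf d}z_{\mathbf d}\,\theta_{j_1}(\mathbf d)\cdots\theta_{j_b}(\mathbf d)\in\mathfrak o((x))\qquad\text{for all }b\ge0\text{ and }j_1,\dots,j_b\ge1.\tag{12}$$

**Step 3: separation.** The term $\Theta_m$ has order at least $\sum m_k(m_k-1)/2$ in $x$. If $\sum km_k=-j<0$, this number is at least 1. It equals 1 only when one entry $m_k$ is $-1$ and all the others are $0$ or $1$. In that case $k\ge j$, and if $k=j$ then all the others are $0$.

Since $e_{-1}(h)=h$, Proposition 5 shows that $\theta_j(\mathbf d)$ is a power series in $x$ with

$$\theta_j(\mathbf d)|_{x=0}=\sum_{k\ge j}c_{jk}d_k,\qquad c_{jk}\in\mathfrak o,\quad c_{jj}\in\mathfrak o^\times .$$

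The $c_{jk}$ do not depend on $\mathbf d$. This system is triangular, so the values of $\theta_1,\dots,\theta_d$ at $x=0$, $q=1$ determine $\mathbf d$. Hence a general rational linear combination $\theta$ of them takes distinct values on the finitely many $\mathbf d$. By (12) and Lemma 7, every $z_{\mathbf d}$ lies in $\mathfrak o((x))$.

**Step 4: conclusion.** Divide $z_{\mathbf d}$ by its leading term and take the logarithm. This shows that $\int_{S_\ell}\mathcal F^s$, evaluated at $\varepsilon_1=0$ and $\varepsilon_2=\eta$, lies in $\mathfrak o$.

Put $\psi(\varepsilon_1,\varepsilon_2)=\mathcal F^s(\varepsilon_2\mathbf d;\varepsilon_1,\varepsilon_2)/\varepsilon_2$. By localization, the integral is

$$\big(\psi(\varepsilon_1,\varepsilon_2)-\psi(-\varepsilon_1,\varepsilon_2-\ell\varepsilon_1)\big)/\varepsilon_1 .$$

Letting $\varepsilon_1\to0$, we find

$$\eta^{s-2}\sum_i\Big(\big(\ell(s-1)+2i\big)\varphi^s_{i0}(\mathbf d)+2\varphi^s_{i1}(\mathbf d)\Big)\in\mathfrak o .$$

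This holds for every $\ell<0$, every $r$, and every nonzero $\mathbf d\in\mathbb Z_{\ge0}^r$. By interpolation over $\mathbb Q$, all coefficients of this polynomial in $(\ell,\mathbf d)$ lie in $\mathfrak o$. The coefficient of $\ell$, separated by degree in $\mathbf d$, gives the claim for $j=0$. The remaining terms then give it for $j=1$. ∎

Put $\varphi_{ij}=\sum_s\varphi^s_{ij}$. By Proposition 6 we may **define**

$$(F_0,F_1,F_2,F_3)=\big(\eta^{-2}\varphi_{00}(\eta h),\ \eta^{-1}\varphi_{10}(\eta h),\ \varphi_{20}(\eta h),\ \varphi_{01}(\eta h)\big)\Big|_{q=1}.$$

## 6. Proof of formula (1)

First let $S$ be projective and toric, and fix $\beta\vdash L$. The sequences $D$ with classes $\beta$ are the fixed points of $\prod_k|\beta_k|$. Since $H^2(\mathcal O(D_k))=0$,

$$\chi(\mathcal O(D_k))-\chi(\mathcal O)=T_{D_k}|\beta_k|-H^1(\mathcal O(D_k)).$$

So the sum over these $D$ in Proposition 4 is the localization of an integral over $\prod|\beta_k|$. In that integral, $D_k$ is replaced by the universal divisor, and the integrand includes the Euler classes of the bundles $H^1(\beta_k)\otimes\mathcal O(1)$.

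Set $\varepsilon=0$, and let $h_k$ be the hyperplane class of $|\beta_k|$. The universal divisor has class $\beta_k+h_k$, and $\dim|\beta_k|-h^1(\beta_k)=v(\beta_k)$. Therefore

$$P(L;n)|_{\varepsilon=0}=\sum_{\beta\vdash L}\Lambda(\beta)\Big[\prod h_k^{v(\beta_k)}\Big]\Big(\sum kh_k\Big)^n\exp\int_S\mathcal F(\beta+h,c_1,c_2).$$

By Taylor's formula, the last integral is

$$\tfrac12\sum(\beta_k\beta_l)\,\partial_k\partial_l\varphi_{00}-\sum(K\beta_k)\,\partial_k\varphi_{10}+K^2\varphi_{20}+c_2(S)\varphi_{01}.$$

Replace $h$ by $\eta h$; to compensate, the $\beta$-term acquires the factor $\eta^{n-\sum v(\beta_k)}$. Multiply by $\eta^{-n-KL}$ and set $q=1$. By Lemma 1 the left side becomes $N(L;n)$. By (11) and Proposition 6 the $\beta$-term becomes $R(\beta;n)$. This proves (1) for toric $S$.

Every other rational surface is an iterated blow-up of a Hirzebruch surface. Moving the centres gives a smooth projective family over a connected base, with constant Picard lattice and a toric member. The invariant $N(L;n)$ is constant in this family.

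Only classes with $v(\beta_k)\ge0$ matter on the right side of (1). For such a class, Riemann–Roch shows that exactly one of $\beta_k$ and $K-\beta_k$ is effective. Both conditions are closed on the base, so effectivity is constant. Thus the right side is constant as well. ∎

The last assertion of Theorem A is proved in the next section.

## 7. Severi degrees

For an integral curve $\Gamma$, put $e_\Gamma=-K\Gamma+p_g(\Gamma)-1$. If $-K\Gamma\ge1$, then $e_\Gamma\ge0$, with equality exactly when $\Gamma$ is rigid. We use three facts from [KS].

- **(a)** [KS, Lem. 7]. If $\beta$ is effective, then $\dim|\beta|\ge v(\beta)$. Equality holds if $|\beta|$ has a reduced member all of whose components satisfy $-K\Gamma\ge1$.
- **(b)** [KS, Prop. 15, in Tyomkin's appendix]. Integral curves $\Gamma$ of fixed class and geometric genus, with $-K\Gamma\ge1$, form a family of dimension at most $e_\Gamma$. If $-K\Gamma\ge2$, the nonimmersed ones form a family of dimension less than $e_\Gamma$.
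- **(c)** [KS, Lem. 9]. The variety $|L|^\delta$ has codimension at most $\delta$ everywhere.

### Proof of Theorem B

By (a), $\dim|L|=v(L)$. A reduced curve in $|L|$ has cogenus $\delta$ exactly when its components satisfy $\sum e_\Gamma=v(L)-\delta=n$. Since $\dim V<n$, facts (b) and (c) show that $|L|^\delta$ has pure dimension $n$. By (b), each class contains finitely many rigid curves, so the sum in (2) is finite.

Fix $n$ general points. No member of $V$ passes through all of them. Let $L'$ be a class with $L-L'$ effective, and let $D\in|L'|$ pass through the points. Then $D$ has no component as in condition 2 or 3.

By (b), the distinct components of $D$ satisfy $n\le\sum e_\Gamma$. Suppose equality holds. Then all components are immersed, and the points are smooth points of $D_{\rm red}$ lying on no rigid component. Let $M(L')$ be the number of such $D$ that are reduced and have no rigid component. It is finite.

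Let $f:C\to S$ be a stable map through the points, in the moduli space defining $N(L';n)$. Let $C_a$ be the normalizations of its noncontracted components. Then

$$n=g-1-KL'\ \ge\ \sum_a\big(g(C_a)-1-K\cdot f_*C_a\big)\ \ge\sum_{\Gamma\subset f(C)}e_\Gamma\ \ge\ n .$$

For the first inequality, each node of $C$ not on a contracted component adds 1 to $g-1$. A maximal connected contracted subcurve, of arithmetic genus $g'$ and attached at $s\ge1$ nodes, adds $g'-1+s$. This is positive by stability, since the subcurve carries at most one marked point.

All the inequalities are therefore equalities. So $C$ is smooth, each component maps birationally onto an immersed curve, and only rigid curves are covered more than once.

The normal bundle $\omega_C\otimes f^*K^{-1}$ has no $H^1$. Hence the moduli stack is smooth of the expected dimension at $f$. By generic smoothness, the evaluation map is étale there. If $f$ covers each rigid curve $\Gamma$ exactly $m_\Gamma$ times, it contributes $1/|\operatorname{Aut}f|=1/\prod m_\Gamma!$. Thus

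$$N(L';n)=\sum_m\frac{M(L'-\sum m_\Gamma\Gamma)}{\prod m_\Gamma!}.$$

The degree of $|L|^\delta$ is the number of its members through the points. This follows from generic smoothness for the incidence variety, which is generically reduced because the curves are reduced. So

$$\deg|L|^\delta=\sum_{m_\Gamma\in\{0,1\}}M\Big(L-\sum m_\Gamma\Gamma\Big).$$

Eliminate $M$ using $(1+z)e^{-z}=\sum_m(-1)^m(1-m)z^m/m!$, and apply (1). This gives (2). ∎

### End of the proof of Theorem A

For a nontrivial decomposition, the map $\prod|\beta_k|\to|L|_{\rm nr}$ sending $(D_k)$ to $\sum kD_k$ is finite. By (a),

$$\sum v(\beta_k)\le\dim|L|_{\rm nr}.\tag{13}$$

Write $v_k=v(\beta_k)$. Clearly $R(\beta;n)=0$ if $\sum v_k<n$. Since $\Psi_\beta(0)=0$, we also have

$$R(\beta;n)=c(\beta)\,n!\prod_k\frac{k^{v_k}}{v_k!}>0\qquad\text{if all }v_k\ge0\text{ and }\sum v_k=n.\tag{14}$$

The trivial decomposition contributes $[h_1^\delta]\exp\Psi_{(L)}(h_1,0,\dots)$. Take $(\mathbb P^2,\mathcal O(d))$ or $(\mathbb P^1\times\mathbb P^1,\mathcal O(d,d))$ with $d\gg\delta$. By (13), only the trivial decomposition contributes. By Theorem B and [KS], its contribution is $G_\delta$.

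Both $\Psi_{(L)}$ and $\log\sum G_\delta h_1^\delta$ are linear in $(L^2,LK,K^2,c_2)$; for the latter, see [G, T]. The Chern numbers of our examples span $\mathbb Q^4$. So the two series agree identically. ∎

### Proof of Theorem C

In (2), the inner sum for $m$ is $N(L';n)$, where $L'=L-\sum m_\Gamma\Gamma$. If a term with $m\ne0$ is nonzero, then all nonzero $m_\Gamma$ are at least 2, and $\dim|L'|\ge n$. So $Y=\sum m_\Gamma\Gamma+|L'|$ lies in $|L|_{\rm nr}$ and has dimension at least $n$.

If $\dim|L|_{\rm nr}<n$, there is no such term. By (13), only $G_\delta$ remains.

Now suppose $\dim|L|_{\rm nr}=n$. By (13) and (14), all nontrivial decompositions of $L$ contribute nonnegatively. Write a general member of an $n$-dimensional component of $|L|_{\rm nr}$ as $\sum kD_k$, with $\sum D_k$ reduced. It does not lie in $V$, so (a) gives $\dim|D_k|=v(D_k)$ and $\sum v(D_k)=n$. This decomposition contributes positively.

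It remains to treat a nonzero term with $m\ne0$. Here $Y$ is a component of $|L|_{\rm nr}$. Let $D\in Y$ be general, so that $D\notin V$, and choose $E$ with $m_E\ge2$. Then:

$(*)$ every nonreduced curve near $D$ contains $E$ with the same multiplicity as $D$ does.

It follows that $\dim|E|=0$, since otherwise we could move all copies of $E$ together. By (a), $p_a(E)=v(E)=0$, so $E$ is a $(-1)$-curve. Since $|L|$ has a reduced member, $LE\ge-1$. Hence $E$ meets another component $\Gamma$ of $D$.

By (a), $\dim|E+\Gamma|>\dim|\Gamma|$, so $E+\Gamma$ moves to a curve not containing $E$. Then $(*)$ forces $D-E-\Gamma$ to be reduced, and it forbids $D\ge2(E+\Gamma)$. Thus $D=2E+A$, with $A$ reduced and not containing $E$.

Consequently $m$ is supported on $E$, with $m_E=2$. Also $\dim|L'|=v(L')=n$, and $|L'|$ has a reduced member. So $N(L';n)=G_0=1$, by Theorem A and (13), and the term equals $-\frac12$.

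On the other hand, $L'E=LE+2\ge1$. By (14), the decomposition $(L',E)$ of $L$ contributes $\frac12\,9^{L'E}\ge\frac92$. Different curves $E$ give different decompositions, so the total correction is positive. ∎

## 8. The plane: proof of Theorem D

Let $H$ be the class of a line. The general member of each component of $|dH|^\delta$ is nodal [KS, Prop. 2]. So $N^{d,\delta}=\deg|dH|^\delta$, and this is given by (1).

### The contributing decompositions

For a nontrivial decomposition, let $b=\deg\sum\lfloor k/2\rfloor\beta_k$, so that $1\le b\le d/2$. The corresponding curves contain a double curve of degree $b$. Such curves have codimension $b(4d-5b+3)/2$, so the decomposition contributes only if $\delta$ is at least this number.

For $b\ge2$, this number is at least $2d-1+(b-1)(3b-2)/2>2d$. If also $d\ge5$, it is at least $3d-2$: it is concave in $b$, and the bound holds at $b=2$ and $b=d/2$.

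For $b=1$ there are two possible decompositions. The decomposition $((d-3)H,0,H)$, for $d\ge3$, contributes only if $\delta\ge3d-2$. The other is $\beta=(aH,H)$, which has

$$c(\beta)=8\cdot9^a,\qquad(v_1,v_2)=(\nu-1,\,2).$$

So in every case of Theorem D, only $\beta=(aH,H)$ corrects $G_\delta$. For $\delta=2d-1+j$ we have $n=\nu+1-j$, and

$$N^{d,\delta}-G_\delta(d)=8\cdot9^a\sum_{i=0}^22^i\binom ni\big[h_1^{j-2+i}h_2^{2-i}\big]\exp\Psi_\beta.\tag{15}$$

The sum is a polynomial in $d$, which proves the last assertion of the theorem. The case $j=0$ is the first formula.

### The linear terms of $\Psi$

On any $S$, let $\beta=(\beta_1,\beta_2)$, and let $\alpha_1,\alpha_2$ be the coefficients of $h_1,h_2$ in $\Psi_\beta$. Put

$$\xi=\partial_1^2\partial_2F_0(0),\qquad\zeta=\tfrac12\partial_1\partial_2^2F_0(0),\qquad\sigma=-\partial_1\partial_2F_1(0).$$

The definition of $\Psi_\beta$ gives

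$$\alpha_1=G_1(S,\beta_1)+\xi\,\beta_1\beta_2+\zeta\,\beta_2^2+\sigma\,K\beta_2,$$

$$\alpha_2=\tfrac12\xi\,\beta_1^2+2\zeta\,\beta_1\beta_2+\sigma\,K\beta_1+\tau(S,\beta_2),$$

where $\tau$ does not depend on $\beta_1$. We find the constants by applying (1) to small classes. We use the classical polynomials (see [G])

$$G_1=3L^2+2LK+c_2,\qquad2G_2=G_1^2-42L^2-39LK-6K^2-7c_2 .$$

Take $S=\mathbb F_1$, with fibre $f$ and $(-1)$-curve $E$, and write $\tau=\tau(\mathbb F_1,f)$.

| $L$ | $n$ | decompositions | equation (1) |
|---|---|---|---|
| $2f$ | 0 | $(2f),\ (0,f)$ | $0=48+2\tau$ |
| $3f$ | 1 | $(3f),\ (f,f),\ (0,0,f)$ | $0=111+2(\tau-6\sigma)+1$ |
| $f+2E$ | 0 | $(f+2E),\ (f,E)$ | $0=48+\frac92(\xi-\zeta-\sigma)$ |
| $f+3E$ | 1 | $(f+3E),\ (f+E,E),\ (f,0,E)$ | $\frac16=1+\frac12(1-\zeta-\sigma)+\frac49$ |

In the first three rows, a stable map would need at least $1-g=4,5,4$ connected components respectively. That is impossible, so $N=0$. In the last row, the only map consists of the fibre through the point and three copies of $E$, so $N=1/3!$. Solving,

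$$\tau=-24,\qquad\sigma=\tfrac{16}3,\qquad\zeta=-\tfrac{16}9,\qquad\xi=-\tfrac{64}9 .$$

On $\mathbb P^2$, take $L=2H$ and $n=1$. Here $N=0$, and $G_4(2)=480$ by [B]. So $0=480+16\,\tau(\mathbb P^2,H)$, that is, $\tau(\mathbb P^2,H)=-30$.

For $\beta=(aH,H)$ we now have

$$9\alpha_1=27a^2-118a-133,\qquad9\alpha_2=-32a^2-176a-270 .$$

For $j=1$, the right side of (15) is $16\cdot9^a\,\nu\,\big((\nu-1)\alpha_1+\alpha_2\big)$. Substituting $\nu-1=a(a+3)/2$ gives the second formula of Theorem D.

### The threshold

By Descartes' rule of signs, the quartic in Theorem D has exactly one positive root. Its values at $a=0,5,6$ are $-540$, $-5820$ and $2118$. So it has no nonnegative integer root.

For $\delta\ge3$, put $d=\lceil\delta/2\rceil\ge2$. Then $\delta\in\{2d-1,2d\}$, so $N^{d,\delta}\ne G_\delta(d)$. Equality holds for all larger $d$ by [KS]. Hence the threshold is $\lceil\delta/2\rceil+1$. ∎

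**A check.** The following values of Block's node polynomials [B] were not used in the proof. All six differences agree with Theorem D.

| $(d,\delta)$ | $(3,5)$ | $(3,6)$ | $(4,7)$ | $(4,8)$ | $(5,9)$ | $(5,10)$ |
|---|---|---|---|---|---|---|
| $G_\delta(d)$ | $-1728$ | $44448$ | $-54432$ | $1775520$ | $-1276110$ | $42535665$ |
| $N^{d,\delta}$ | $0$ | $0$ | $0$ | $0$ | $6930$ | $945$ |

## References

- [B] F. Block, *Computing node polynomials for plane curves*, arXiv:1006.0218.
- [CO] E. Carlsson, A. Okounkov, *Exts and vertex operators*, Duke Math. J. 161 (2012).
- [G] L. Göttsche, *A conjectural generating function for numbers of curves on surfaces*, Comm. Math. Phys. 196 (1998).
- [GSY] A. Gholampour, A. Sheshmani, S.-T. Yau, *Nested Hilbert schemes on surfaces: virtual fundamental class*, arXiv:1701.08899.
- [GT] A. Gholampour, R. P. Thomas, *Degeneracy loci, virtual cycles and nested Hilbert schemes I, II*, arXiv:1709.06105, arXiv:1902.04128.
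- [K] S. Kleiman, *Curve counting à la Göttsche*, arXiv:1302.1439.
- [KS] S. Kleiman, V. Shende, with an appendix by I. Tyomkin, *On the Göttsche threshold*, arXiv:1204.6254.
- [KST] M. Kool, V. Shende, R. P. Thomas, *A short proof of the Göttsche conjecture*, Geom. Topol. 15 (2011).
- [KT] M. Kool, R. P. Thomas, *Reduced classes and curve counting on surfaces I, II*, Algebr. Geom. 1 (2014).
- [L] A.-K. Liu, *The algebraic proof of the universality theorem*, arXiv:math/0402045.
- [MOOP] D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, *Gromov–Witten/Donaldson–Thomas correspondence for toric 3-folds*, Invent. Math. 186 (2011).
- [MPT] D. Maulik, R. Pandharipande, R. P. Thomas, *Curves on K3 surfaces and modular forms*, J. Topol. 3 (2010).
- [NY] H. Nakajima, K. Yoshioka, *Instanton counting on blowup I*, Invent. Math. 162 (2005).
- [PP] R. Pandharipande, A. Pixton, *Gromov–Witten/Pairs descendent correspondence for toric 3-folds*, arXiv:1203.0468.
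- [PT1] R. Pandharipande, R. P. Thomas, *The 3-fold vertex via stable pairs*, arXiv:0709.3823.
- [PT2] R. Pandharipande, R. P. Thomas, *Stable pairs and BPS invariants*, J. Amer. Math. Soc. 23 (2010).
- [S] I. Schur, *Über die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen*, J. Reine Angew. Math. 139 (1911).
- [T] Y.-J. Tzeng, *A proof of the Göttsche–Yau–Zaslow formula*, J. Differential Geom. 90 (2012).
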